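\documentclass[english]{article}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the complexity of approximating the complex roots of lacunary polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polynomial whose exponents are written in binary may have exponentially many complex roots.
Aldi, Gharibian and Rudolph took the task of approximating one of them as the defining problem of a new class of total search problems, SFTA, and left its complexity open.

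We prove that this task can be solved in deterministic polynomial time, and that every root is accessible at polynomial cost.
The roots can be numbered, with multiplicity, so that the $k$-th one is computed to $b$ bits in time polynomial in $b$ and in the size of the sparse input.
The method extends to sums of linearly independent products of powers of dense polynomials.
It rests on finding segments along which the argument of the polynomial can be followed at a cost polylogarithmic in the degree.

We also count the roots in any square exactly, after moving its sides by an inverse polynomial fraction of their length.
If the margin is exponentially small, counting becomes \#P-hard.
\end{abstract}

\section{Introduction}

Let $f=c_1x^{e_1}+\dots+c_tx^{e_t}$ be a polynomial with nonzero Gaussian rational coefficients and exponents $0\le e_1<\dots<e_t=D$.
We call $f$ \textit{lacunary} when it is given by the list of pairs $(c_j,e_j)$, written in binary.
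The degree $D$ may then be exponential in the size of the input.
An efficient algorithm can neither list the roots of $f$, nor expand $f$ around a new origin.

The roots typically crowd near a few circles, at mutual distances of order $1/D$, and the values of $f$ change on the same scale.
A useful approximation must therefore have more than $\log D$ correct bits.
Accordingly, we ask for accuracy $2^{-b}$ in time polynomial in $b$ and in the input size.

This question belongs to the theory of total search problems, since the fundamental theorem of algebra guarantees that an answer exists.
Aldi, Gharibian and Rudolph \cite{AGR} defined the class SFTA (Sparse Fundamental Theorem of Algebra) by polynomial-time reducibility to the task of finding an approximate root, of modulus at most $1+2\log(D)/D$, of a monic lacunary polynomial.
They proposed it as a new subclass of TFNP, next to the class MHS that comes from the multihomogeneous B\'ezout theorem.
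They embedded SFTA in a zero-error version of MHS, and conjectured that $\mathrm{SFTA}\subseteq\mathrm{MHS}$.

\paragraph{Previous work:}
All roots of a polynomial can be approximated in time polynomial in the degree, the coefficient size and the precision \cite{Sch,Pan02}.
Root finding by subdivision of a square goes back to Weyl \cite{Weyl}, and Wilf \cite{Wilf} combined it with the argument principle on rectangles.
For polynomials given by an evaluation oracle, Louis and Vempala \cite{LV} approximate the largest root of a real-rooted polynomial with a number of queries logarithmic in the degree.
Pan \cite{Pan18} treats complex roots with a number of queries polynomial in the number of roots near the search domain, which is exponential in our setting.

For lacunary input, integer roots \cite{CKS} and rational factors of small degree \cite{Len} can be found in polynomial time.
Rojas and Ye \cite{RY} studied the real roots of trinomials.
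The closest work to ours is that of Jindal and Sagraloff \cite{JS}.
In polynomial time they cover the real roots of a real $t$-nomial by fewer than $2t$ discs of prescribed small radius, centred on the real axis, and they count the complex roots in each disc.

In the opposite direction, Plaisted \cite{Pla} proved that it is NP-hard to decide whether a lacunary polynomial has a root on the unit circle.
Related counting problems are \#P-hard \cite{GKS}.

\paragraph{Our contribution.}
We show that the roots of a lacunary polynomial admit a numbering $\zeta_1,\dots,\zeta_D$, independent of the precision, such that $\zeta_k$ can be approximated from $(f,k)$ in deterministic polynomial time (Theorem~\ref{thm:access}).
No assumption is made on multiplicities or on root separation.
We can also find a root whose modulus is essentially at most the geometric mean of all the moduli.
It follows that every problem in SFTA is solvable in polynomial time (Corollary~\ref{cor:sfta}).
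This determines the class and proves the conjectured inclusion.

Our counting and numbering algorithms apply to the larger family of sums of power products, which is closed under M\"obius changes of the variable.
They rest on a cutting theorem (Theorem~\ref{thm:cut}), which evaluates the argument principle exactly even when exponentially many roots are enclosed.
Its proof uses Wronskians, as Voorhoeve and van der Poorten \cite{VP} and Koiran, Portier and Tavenas \cite{KPT} do for bounding numbers of zeros.
It also uses an elementary case of Yomdin's principle that near-critical values are rare \cite{Yom}, and a perturbation step similar to the admissible points of \cite{JS}.

Section~\ref{sec:prelim} describes the input and proves two estimates.
Section~\ref{sec:roots} contains the algorithms.
Section~\ref{sec:hard} shows that the margin which we allow when counting cannot be made exponentially small.
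We end with some open questions.

\section{Sums of power products and their special points}\label{sec:prelim}

In this section we attach to the input a set of polynomially many points, away from which the polynomial is under quantitative control.
Roots are always counted with multiplicity, and running times are measured in bit operations.
We write $\Delta(z,\rho)$ for the closed disc of centre $z$ and radius $\rho$.
A power of two may have a negative exponent.

\subsection{The input}

\begin{definition}\label{def:spp}
A \emph{sum of power products} is a polynomial presented as
\[
f=g_1+\dots+g_t,\qquad g_j=\prod_{l=1}^m p_l^{\,e_{lj}},
\]
where the $p_l\in\QQ(\ii)[x]$ are nonzero and given by their full lists of coefficients, the integers $e_{lj}\ge0$ are given in binary, and $g_1,\dots,g_t$ are linearly independent over $\CC$.
We denote by $L\ge2$ the bit size of the presentation and put $E=\max(1,\deg g_1,\dots,\deg g_t)$, so that $\log E=O(L)$.
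\end{definition}

The $p_l$ may be constants.
A lacunary polynomial is presented in this way with $p_1=x$ and with its coefficients as the remaining $p_l$.

We use the following standard polynomial-time subroutines.
Here $T\in\QQ(\ii)[x]$ is dense and nonzero, and $J$ is a segment with endpoints in $\QQ(\ii)$.
\begin{enumerate}
\item[(D1)] Approximate all roots of $T$ to $B$ bits \cite{Sch,Pan02}.
\item[(D2)] Decide whether $|T|\ge\eta$ on $J$, for a rational $\eta>0$, by Sturm sequences \cite{BPR}.
\item[(D3)] If $T$ has no root on $J$, compute a continuous branch of $\log T$ at the endpoints of $J$ to $B$ bits.
If moreover $0\notin J$, compute $\int_J\log T\,dx/x$ to $B$ bits.
\end{enumerate}
For (D3), the singularities are algebraic numbers of polynomial size, so their distance from $J$ is at least $2^{-\mathrm{poly}}$.
Hence $J$ splits into polynomially many parts, each shorter than half its distance from the singularities, and one sums Taylor series on each part.
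We also evaluate logarithms, and exponentials of numbers whose real part is bounded above, to $B$ bits \cite{BZ}.

\subsection{Special points}

Put $P=p_1\cdots p_m$ and $U_j=Pg_j'/g_j=\sum_l e_{lj}\,p_l'\,P/p_l$.
Define polynomials $A_{k,j}$ for $0\le k<t$ by
\[
A_{0,j}=1,\qquad A_{k+1,j}=PA_{k,j}'+(U_j-kP')A_{k,j}.
\]
Then $P^kg_j^{(k)}=A_{k,j}\,g_j$, and therefore
\begin{equation}\label{eq:wr}
P^kf^{(k)}=\sum_{j=1}^tA_{k,j}\,g_j\qquad(0\le k<t).
\end{equation}
The determinant $W=\det(A_{k,j})$ is the Wronskian of the $g_j$, multiplied by a nonzero rational function.
Thus the independence required in Definition~\ref{def:spp} is equivalent to $W\ne0$.
It also implies that $U_j\neq U_k$ for $j\ne k$.
The roots of the nonzero polynomial
\[
\Pi=P\cdot W\cdot\prod_{j<k}(U_j-U_k)
\]
will be called \textit{special points}, and we set $d=\max(1,\deg\Pi)$.
All these polynomials can be computed in dense form in time $L^{O(1)}$.

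For a pair of distinct indices we write
\[
H_{jk}=\log|g_j/g_k|,\qquad w_{jk}=(U_j-U_k)/P .
\]
The horizontal derivative of $H_{jk}$ is $\Re w_{jk}$, and its vertical derivative is $-\Im w_{jk}$.

\begin{lemma}\label{lem:strip}
Let $R$ and $r$ be the powers of two with $\frac1{40d}<R\le\frac1{20d}$ and $\frac R{200d}<r\le\frac R{100d}$.
In polynomial time one can find a multiple $y_0$ of $R$, with $R<y_0<1-R$, such that the strip $\Omega=\{z:|\Im z-y_0|\le R\}$ is at distance at least $R$ from every special point.
On $\Omega$ we have $|g_j'/g_j|\le E/R$.
Moreover, each $w=w_{jk}$ satisfies
\begin{equation}\label{eq:slow}
|w(z')-w(z)|\le\frac{|z'-z|}{50r}\,|w(z)|\qquad(z,z'\in\Omega,\ |z'-z|\le8r).
\end{equation}
\end{lemma}
\begin{proof}
Approximate the special points within $R$, and consider the heights $8R\nu$ for $1\le\nu\le d+1$.
The imaginary part of an approximation is at distance less than $4R$ from at most one of them.
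Any remaining height can serve as $y_0$.

The function $g_j'/g_j$ is a sum of $\deg g_j$ terms $1/(z-\alpha)$ with $\alpha$ special, which gives the first bound.
In the same way $|w'/w|\le d/R\le1/(100r)$ on $\Omega$.
Integrating along $[z,z']$ and using $e^s-1\le2s$ for $0\le s\le1$ gives \eqref{eq:slow}.
\end{proof}

Let $M(z)=\max_j|g_j(z)|$.
The next lemma says that the terms of $f$ cancel to high precision only close to a root.

\begin{lemma}\label{lem:lower}
There is an absolute integer constant $c$ with the following property.
For an integer $a\ge1$ put
\[
\lambda=2^{-(La)^c},\qquad \eta(\varepsilon)=\left(\frac{\lambda\,(\varepsilon/2)^t}{2\cdot t!}\right)^3 .
\]
Suppose that $|z|\le a+2$, $0<\varepsilon\le R/(2E)$ and $\Delta(z,\varepsilon)\subset\Omega$.
Then $M\le2M(z)$ on $\Delta(z,\varepsilon)$, and:
\begin{enumerate}
\item[(i)] some $z'\in\Delta(z,\varepsilon)$ has $|f(z')|\ge\eta(\varepsilon)M(z)$;
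\item[(ii)] if $f$ has no root in the interior of $\Delta(z,\varepsilon)$, then $|f(z)|\ge\eta(\varepsilon)M(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bound on $M$ follows from $|g_j'/g_j|\le E/R$.
The value $|W(z)|$ is at least $R^{\deg W}$ times the modulus of the leading coefficient of $W$.
The values at $z$ of $P^k$ and of the cofactors of $(A_{k,j})$ are at most $2^{(La)^{O(1)}}$.
Solving \eqref{eq:wr} by Cramer's rule, we obtain, for a suitable $c$,
\begin{equation}\label{eq:jet}
\max_{0\le k<t}|f^{(k)}(z)|\ge\lambda M(z).
\end{equation}
By Cauchy's inequalities the maximum of $|f|$ on $\Delta(z,\varepsilon)$ is at least $\lambda\varepsilon^tM(z)/t!$.
This proves (i).

Under the hypothesis of (ii), the function $u=\log(2tM(z)/|f|)$ is harmonic and nonnegative inside the disc.
Harnack's inequality gives $u\ge u(z)/3$ on $\Delta(z,\varepsilon/2)$.
Cauchy's inequalities on this smaller disc, together with \eqref{eq:jet}, yield
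\[
\lambda\le2\cdot t!\,(2/\varepsilon)^t\,e^{-u(z)/3}.
\]
Hence $|f(z)|=2tM(z)e^{-u(z)}\ge\eta(\varepsilon)M(z)$.
\end{proof}

\section{Computing the roots}\label{sec:roots}

We first construct segments along which $f$ has a short approximate description.
We then use them as the sides of rectangles, in order to count and to number the roots.
The application to SFTA comes last.

\subsection{A cutting theorem}

\begin{definition}\label{def:cut}
A \emph{cut} for $f$ is a segment on which neither $f$ nor $P$ vanishes, together with a partition into subsegments $J$ with endpoints in $\QQ(\ii)$, an index $j(J)$ for each of them, and a procedure which, given $B\ge1$, returns dense polynomials $T_J\in\QQ(\ii)[x]$ such that
\[
T_J\neq0\quad\text{and}\quad\left|\frac{f}{g_{j(J)}T_J}-1\right|\le2^{-B}\qquad\text{at every point of }J.
\]
\end{definition}

Given a cut, the increment of $\arg f$ along any rational part of it can be approximated by applying (D3) to the $T_J$ and the $p_l$.
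The increments of $\arg p_l$ are multiplied by the exponents $e_{lj}$, which costs only $O(L)$ additional bits of precision.

\begin{example}
The roots of $(x+1)^D-(x-1)^D$ lie on the imaginary axis, where the two terms have equal modulus.
A unit segment which runs along this axis near the origin passes close to a number of roots of order $D$.
A horizontal unit segment sees a single dominant term, except on a stretch of length of order $1/D$.
Our task is to avoid the first situation for all pairs of terms at once.
\end{example}

\begin{theorem}\label{thm:cut}
Given a sum of power products $f$ and an integer $a\ge1$, one can compute in deterministic time $(La)^{O(1)}$ a dyadic number $y\in(0,1)$, with denominator at most $E\cdot(La)^{O(1)}$, and a cut on the segment $[0,a]+\ii y$.
The procedure attached to the cut runs in time $(LaB)^{O(1)}$.
\end{theorem}

The proof has three steps.
We fix $R,r,y_0$ and $\Omega$ as in Lemma~\ref{lem:strip}.
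Let $q$ be the power of two with $6t^2a/r<q\le12t^2a/r$.
Let $\ell_0$ be the largest power of two not exceeding $\min(r/q,\,R/(64E))$.
Note that $q$ and $1/r$ are at most $(La)^{O(1)}$.

\paragraph{First step (avoiding tangencies).}
We consider the $q^2$ \textit{candidate} segments
\[
[0,a]+\ii\,(y_0+\nu r/q^2),\qquad0\le\nu<q^2 .
\]
Divide each of them into $aq/r$ \textit{pieces} of length $r/q$.
The pieces lying over the same real interval form a \textit{column}.
Fix a pair $j<k$, and write $H=H_{jk}$ and $w=w_{jk}$.
A piece with left endpoint $z$ is \textit{tangent} for this pair if
\begin{equation}\label{eq:tangent}
|\Re w(z)|\le\frac{|w(z)|}{q}\qquad\text{and}\qquad|H(z)|\le\frac{4r\,|w(z)|}{q^2}.
\end{equation}

\begin{lemma}\label{lem:tangent}
Some candidate has no piece that is tangent for any pair.
\end{lemma}
\begin{proof}
Let $z,z'$ be the left endpoints of two pieces in one column which are tangent for the same pair.
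Since $q\ge2$, we have $|\Im w(z)|\ge0.86|w(z)|$.
By \eqref{eq:slow}, on the vertical segment $[z,z']$ the function $\Im w$ has constant sign and modulus at least $0.8|w(z)|$.
Also $|w(z')|\le1.02|w(z)|$.
Therefore
\[
0.8\,|w(z)|\,|z-z'|\le|H(z)|+|H(z')|\le8.08\,|w(z)|\,r/q^2 .
\]
As $w(z)\ne0$, this gives $|z-z'|\le10.1\,r/q^2$.
So a column has at most $11$ tangent pieces for each pair.
The total number of tangent pieces is at most $11\cdot(t^2/2)\cdot(aq/r)<q^2$.
\end{proof}

\paragraph{Second step (adaptive subdivision).}
We subdivide a candidate by bisection, starting from its pieces.
For an interval of length $\ell$ and midpoint $z$, compute rational numbers $\widetilde H_{jk}$ within $1/2$ of $H_{jk}(z)$.
We \textit{accept} the interval if
\begin{equation}\label{eq:accept}
16\,\ell\,|w_{jk}(z)|\le1+|\widetilde H_{jk}|\qquad\text{for all }j<k .
\end{equation}
Otherwise we \textit{reject} it and examine its two halves.
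A rejected interval satisfies
\begin{equation}\label{eq:reject}
16\,\ell\,|w_{jk}(z)|>\max(1,|H_{jk}(z)|)
\end{equation}
for some pair.
Since $|w_{jk}|\le2E/R$, its length exceeds $R/(32E)$.
Hence every interval that occurs has length at least $\ell_0$.

\begin{lemma}\label{lem:budget}
On a candidate without tangent pieces, the number of rejected intervals is at most
\[
35t^2q\cdot\frac{aq}{r}\cdot\bigl(1+\log_2(1/\ell_0)\bigr)=(La)^{O(1)} .
\]
\end{lemma}
\begin{proof}
Fix a pair, a piece with left endpoint $z$, and a length $\ell$.
It suffices to show that at most $69q$ intervals of this length in this piece satisfy \eqref{eq:reject} for this pair.
Along the piece we have $|w-w(z)|\le|w(z)|/(50q)$, by \eqref{eq:slow}.
So the midpoint $z'$ of such an interval satisfies
\begin{equation}\label{eq:mid}
|H(z')|\le17\,\ell\,|w(z)| .
\end{equation}

Suppose first that $|\Re w(z)|>|w(z)|/q$.
Then $H$ is monotone along the piece, with slope at least $|w(z)|/(2q)$ in absolute value.
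Condition \eqref{eq:mid} confines $z'$ to an interval of length at most $68q\ell$, which contains at most $69q$ midpoints.

Otherwise, the second inequality in \eqref{eq:tangent} fails.
Since $|\Re w|\le2|w(z)|/q$ along the piece, $H$ varies on it by at most $2r|w(z)|/q^2$.
Thus $|H|>2r|w(z)|/q^2$ on the whole piece, and \eqref{eq:mid} forces $\ell>2r/(17q^2)$.
The piece contains fewer than $9q$ intervals of such a length.
\end{proof}

We try the candidates in order, and abandon each one as soon as it exceeds the bound of Lemma~\ref{lem:budget}.
By Lemma~\ref{lem:tangent} one of them is not abandoned.
Let $y_1$ be the height of the first such candidate.
It is partitioned into $(La)^{O(1)}$ accepted intervals.

For an accepted interval with midpoint $z$ and length $\ell$, choose $j$ with $\log|g_j(z)|\ge\log M(z)-1$, and put $\Phi=f/g_j$.

\begin{lemma}\label{lem:taylor}
The function $\Phi$ is holomorphic and bounded by $e^4t$ on $\Delta(z,8\ell)$.
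A polynomial in $\QQ(\ii)[x]$ which approximates it within $2^{-B}$ on $\Delta(z,\ell)$ can be computed in time $(LaB)^{O(1)}$.
The disc $\Delta(z,\ell)$ contains at most $\log\bigl(2e^4t/\eta(\ell_0)\bigr)$ roots of $f$.
\end{lemma}
\begin{proof}
The disc $\Delta(z,8\ell)$ lies in $\Omega$, and on it $|w_{kj}|\le2|w_{kj}(z)|$ by \eqref{eq:slow}.
By \eqref{eq:accept}, on this disc we have
\[
H_{kj}\le H_{kj}(z)+|H_{kj}(z)|+\tfrac32\le4\qquad(k\ne j),
\]
because $H_{kj}(z)\le1$.
This proves the first assertion.

Consequently, truncating the Taylor series of $\Phi$ at order $O(B+\log t)$ gives the required accuracy on $\Delta(z,\ell)$.
To compute the truncation, write
\[
\Phi(z+v)=\sum_{k=1}^t\frac{g_k(z)}{g_j(z)}\prod_{l=1}^m\left(\frac{p_l(z+v)}{p_l(z)}\right)^{e_{lk}-e_{lj}} .
\]
The truncated products are computed exactly from the binomial series, and their coefficients have polynomial bit size.
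The numbers $g_k(z)/g_j(z)$ have modulus at most $e$.
They are obtained to polynomially many bits by exponentiating $\sum_l(e_{lk}-e_{lj})\log p_l(z)$.

Finally, Lemma~\ref{lem:lower}(i) gives a point $z'\in\Delta(z,\ell_0)$ with $|\Phi(z')|\ge\eta(\ell_0)/2$.
We have
\[
\Delta(z,\ell)\subset\Delta(z',2\ell)\subset\Delta(z',7\ell)\subset\Delta(z,8\ell).
\]
The last assertion follows from Jensen's formula, since $\log(7/2)>1$.
\end{proof}

\paragraph{Third step (avoiding roots).}
The segment at height $y_1$ may still pass through a root.
By Lemma~\ref{lem:taylor} we can compute an integer $Z=(La)^{O(1)}$ which bounds the number of roots in the union of the discs $\Delta(z,\ell)$.
Let $\varepsilon$ be the largest power of two with $(2Z+1)\varepsilon\le\ell_0/2$, and put $\eta=\eta(\varepsilon)$.
Consider the segments
\[
[0,a]+\ii\,(y_1+2\nu\varepsilon),\qquad0\le\nu\le Z .
\]
Their open $\varepsilon$-neighbourhoods are pairwise disjoint and lie in that union of discs.
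One of these neighbourhoods therefore contains no root.
Along the corresponding segment, Lemma~\ref{lem:lower}(ii) gives $|f|\ge\eta M$, so that $|\Phi|\ge\eta$ on each translated interval.

Approximate each $\Phi$ within $\eta/8$ by a polynomial $T$.
Using (D2), find the first $\nu$ for which every $T$ has modulus at least $\eta/2$ on its translated interval.
We have just seen that such a $\nu$ exists.
Set $y=y_1+2\nu\varepsilon$.
Then $|\Phi|\ge3\eta/8$ on each translated interval $J$.
Any polynomial $T_J$ within $2^{-B}\eta/8$ of $\Phi$ satisfies the condition of Definition~\ref{def:cut}, and Lemma~\ref{lem:taylor} supplies one in polynomial time.

The number $y$ lies between $y_0$ and $y_0+R$, and it is a multiple of $\min(\varepsilon,r/q^2)$.
Its denominator is thus at most $E\cdot(La)^{O(1)}$.
This completes the proof of Theorem~\ref{thm:cut}.\hfill$\square$

\subsection{Counting and numbering the roots}

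If $x_0$ and $h\neq0$ are Gaussian rationals, then $f(x_0+hx)$ is again a sum of power products.
It has the same value of $E$, and its size is polynomial in $L$ and in the sizes of $x_0$ and $h$.
So Theorem~\ref{thm:cut} produces a lengthwise cut inside any horizontal or vertical band whose length is $a$ times its thickness.
All squares and rectangles below have dyadic corners and sides parallel to the axes.

\begin{theorem}\label{thm:count}
Let $f$ be a sum of power products, let $Q$ be a square with side $s$ and bit size $S$, and let $n\ge1$ be an integer.
In deterministic time $(LSn)^{O(1)}$ one can compute a rectangle $Q'\supset Q$ and the exact number $N$ of roots of $f$ in $Q'$.
Each side of $Q'$ is within $s/n$ of the corresponding side of $Q$, measured perpendicularly, and contains no root.
\end{theorem}
\begin{proof}
We may assume that $n$ is a power of two.
Along the outside of each side of $Q$, centre a band of thickness $s/n$ and length $s+2s/n$.
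Apply Theorem~\ref{thm:cut} to the four bands, with $a=n+2$.
The four cuts enclose a rectangle $Q'$.
Compute the increment of $\arg f$ around its boundary with error less than $1$.
By the argument principle this increment is $2\pi N$, so $N$ is determined.
\end{proof}

Exact counts allow us to search for a root by its index, as in Algorithm~\ref{alg:root}.

\begin{algorithm}[htb]
\caption{The root with index $k$}\label{alg:root}
\DontPrintSemicolon
\KwIn{$f$, the rectangle $Q'$ with its four cuts, an index $1\le k\le N$, a precision $b$}
\KwOut{a dyadic approximation of $\zeta_k$}
$X\leftarrow Q'$\;
\While{the diameter of $X$ exceeds $2^{-b}$}{
find a cut across the longer side of $X$, within the middle half of that side\;
let $X_1$ be the lower or left part of $X$, and $X_2$ the other part\;
compute the number $N_1$ of roots in $X_1$\;
\leIf{$k\le N_1$}{$X\leftarrow X_1$}{$X\leftarrow X_2$ and $k\leftarrow k-N_1$}
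}
\Return the centre of $X$\;
\end{algorithm}

\begin{theorem}\label{thm:access}
In the setting of Theorem~\ref{thm:count}, the roots of $f$ in $Q'$ have a numbering $\zeta_1,\dots,\zeta_N$ such that, given $k$ and $b$, Algorithm~\ref{alg:root} approximates $\zeta_k$ within $2^{-b}$ in deterministic time $(LSnb)^{O(1)}$.

In particular, the $D$ roots of a lacunary polynomial have a numbering, depending only on the input polynomial, for which any prescribed root is approximated within $2^{-b}$ in time $(Lb)^{O(1)}$.
\end{theorem}
\begin{proof}
Each new cut is provided by Theorem~\ref{thm:cut} with $a=2$.
If $X$ is a square, we cut horizontally.
Every side of $X_1$ is part of a cut that has already been computed, so $N_1$ is found as in Theorem~\ref{thm:count}.
Two consecutive iterations multiply the longer side of $X$ by at most $3/4$.
Hence there are $O(S+b)$ iterations.

Suppose that the corners at iteration $\nu$ have denominator $2^{S_\nu}$.
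The bound on the denominator in Theorem~\ref{thm:cut} gives
\[
S_{\nu+1}\le S_\nu+\log_2E+O\bigl(\log(L+S+S_\nu)\bigr).
\]
All corners therefore have polynomial size, and the running time follows.

The cut made in a rectangle depends on neither $k$ nor $b$.
Thus all runs take place in one infinite binary tree of rectangles, none of which has a root on its boundary.
By induction, a rectangle containing exactly $N'$ roots is reached by exactly $N'$ indices.
The rectangles reached by a fixed index $k$ are nested, and each contains a root, so they shrink to a root $\zeta_k$.
Far enough down the tree, distinct roots lie in distinct rectangles.
Each root therefore occurs among the $\zeta_k$ as often as its multiplicity.

For a lacunary polynomial, Cauchy's root bound gives a square of bit size $O(L)$ which contains all the roots, and we take $n=1$.
\end{proof}

One can also search for a root by its position.

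\begin{corollary}
Let $f$ be a nonconstant sum of power products, and let $z_0$ be a dyadic point of bit size $S$, at distance $\delta$ from the set of roots.
In time polynomial in $L,S,n,b$ and $\log(2+\delta)$, one can approximate within $2^{-b}$ a root $\zeta$ such that
$|\zeta-z_0|\le(1+1/n)\delta+2^{-b}$.
\end{corollary}
\begin{proof}
Let $n$ be a power of two.
For $\rho=2^{-b},2^{1-b},\dots$, tile the square of centre $z_0$ and side $2\rho$ by squares of side $\rho/(16n)$.
Apply Theorem~\ref{thm:count}, with margin parameter $1$, to each tile.
The resulting rectangle has diameter less than $\rho/(3n)$.
If it contains roots, approximate one of them within $2^{-b-2}$.
Continue for one more value of $\rho$ after the first root is found, and return the approximation closest to $z_0$.

If a root is found at scale $\rho$, then $\delta<2\rho$.
So the least scale $\rho_*\ge\delta$ is examined, and it satisfies $\rho_*\le\max(2\delta,2^{-b})$.
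At that scale we find a root within $\delta+\rho_*/(3n)$ of $z_0$.
Comparing approximations instead of roots adds at most $2^{-b-1}$.
\end{proof}

\subsection{The class SFTA}

The defining problem of SFTA asks for a root in a disc whose boundary may be exponentially close to most of the roots.
We shall see in Section~\ref{sec:hard} that counting in such a disc is hard.
Instead, we guide the search by averages.

\begin{theorem}\label{thm:mean}
Let $f$ be a monic lacunary polynomial of degree $D\ge1$.
In deterministic time $(Lb)^{O(1)}$ one can approximate within $2^{-b}$ a root $\zeta$ with
$|\zeta|\le(1+2^{-b})\,|f(0)|^{1/D}$.
\end{theorem}
\begin{proof}
If $f(0)=0$, we return $0$.
Otherwise consider the real $1$-form
\[
\omega=\log|x|\;d\arg f-\log|f|\;d\arg x .
\]
Away from $0$ and the roots it is closed, since $d\omega=\Im(d\log x\wedge d\log f)=0$.
Let $X$ be a rectangle in the tree of Theorem~\ref{thm:access}.
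Its boundary avoids $0$, because $P(0)=0$.
Stokes' theorem, with small discs around the singular points removed, gives
\begin{equation}\label{eq:green}
\sum_{\zeta\in X}\log|\zeta|=\mathbf 1_{\{0\in X\}}\log|f(0)|+\frac1{2\pi}\int_{\partial X}\omega ,
\end{equation}
where the sum runs over the roots of $f$ in $X$.
On a subsegment $J$ of a cut, with any continuous branch of $\log f$, integration by parts yields
\[
\int_J\omega=\Bigl[\log|x|\,\arg f\Bigr]_{\partial J}-\Im\int_J\log f\,\frac{dx}x .
\]
A suitable branch of $\log f$ differs from $\sum_le_{l,j(J)}\log p_l+\log T_J$ by at most $2^{1-B}$.
Also $\int_J|dx/x|\le2^{\mathrm{poly}}$.
By (D3), the sum in \eqref{eq:green} can therefore be computed to polynomially many bits in polynomial time.

Now descend the tree as in Algorithm~\ref{alg:root}, with a different rule.
Among the parts $X_1,X_2$ which contain a root, choose the one where the computed mean of $\log|\zeta|$ is smaller.
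The mean over $X$ is a convex combination of the means over these parts.
If the means are computed within $2^{-B}$, the true mean thus grows by at most $2^{1-B}$ in each of the $O(L+b)$ iterations.
Initially it equals $\frac1D\log|f(0)|$.
For $B=b+O(\log(L+b))$, the final rectangle contains a root with the required modulus.
\end{proof}

\begin{corollary}\label{cor:sfta}
Every problem in $\mathrm{SFTA}$ is solvable in deterministic polynomial time.
In particular, $\mathrm{SFTA}\subseteq\mathrm{MHS}$.
\end{corollary}
\begin{proof}
Put $\varrho=1+2\log(D)/D$.
The coefficients of an instance are bounded so that a root of modulus at most $\varrho$ always exists \cite{AGR}.
Applied to $x^D+f(0)$, this says that $|f(0)|\le\varrho^D$, which is all we need.

Theorem~\ref{thm:mean} gives a point $z$ within $2^{-b}$ of a root $\zeta$ with $|\zeta|\le(1+2^{-b})\varrho$.
Take $2^b\ge4D$ and set $z'=(1-2^{2-b})z$.
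Then $|z'|\le\varrho$ and $|z'-\zeta|\le2^{5-b}$.
Since $\varrho^D=D^{O(1)}$, we have $|f'|\le2^{O(L)}$ on the disc $\Delta(0,(1+2^{-b})\varrho)$.
For a given tolerance $\epsilon$, a suitable $b=O(L+\log(1/\epsilon))$ therefore gives both $|z'-\zeta|\le\epsilon$ and $|f(z')|\le\epsilon$.

Finally, a total search problem which is solvable in polynomial time reduces to every total search problem.
\end{proof}

\section{On the hardness of counting with a small margin}\label{sec:hard}

The running time in Theorem~\ref{thm:count} is polynomial in the inverse $n$ of the relative margin.
In this section we show that it cannot be made polynomial in $\log n$, unless all \#P functions are computable in polynomial time.
We use Plaisted's idea of encoding assignments by roots of unity \cite{Pla}.

\begin{theorem}\label{thm:hard}
The following problem is \#P-hard.
The input is a lacunary $f\in\ZZ[x]$, a dyadic $\rho\in(0,1)$ and an integer $b$ in unary, with the promise that every root is at distance at least $2^{-b}$ from the circle $|x|=\rho$.
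The output is the number of roots inside this circle.
\end{theorem}
\begin{proof}
We reduce from counting the independent sets of a graph $G$ on the vertices $1,\dots,\nu$, which is \#P-hard \cite{Val}.
Assume $\nu\ge2$, and put
\[
K=1+2^\nu\nu!,\qquad m_j=2+K(j\cdot\nu!-1),\qquad N=m_1\cdots m_\nu,\qquad N_j=N/m_j .
\]
We have $m_j\equiv2\pmod K$ and $m_j\equiv1\pmod{\nu!}$, so $m_j$ is coprime to $K\cdot\nu!$.
Since $m_j-m_k=(j-k)K\cdot\nu!$, the $m_j$ are pairwise coprime.
Let $C_k=2-x^k-x^{-k}$, and define
\[
F=C_N+\sum_{\{j,k\}\text{ edge of }G}C_{N_j}C_{N_k},\qquad f=x^NF .
\]
As $N_j+N_k<N$, the polynomial $f$ has degree $2N$ and $f(0)=-1$.
It has polynomial size, and its roots are invariant under $x\mapsto1/x$.

On the unit circle, $C_k(e^{\ii\theta})=4\sin^2(k\theta/2)\ge0$.
So the set $\mathcal Z$ of distinct roots of $f$ on this circle consists of the $N$-th roots of unity $x$ for which $\{j:x^{N_j}\ne1\}$ is independent in $G$.
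By the Chinese remainder theorem,
\[
|\mathcal Z|=\sum_{I\text{ independent}}\ \prod_{j\in I}(m_j-1).
\]
Modulo $K$ this is the number of independent sets.
Since $K>2^\nu$, that number is determined by $|\mathcal Z|$.

It remains to separate $\mathcal Z$ from the other roots.
Put $h(\theta)=F(e^{\ii\theta})$ and $A=27\nu^2N^3$.
The first three derivatives of $h$ are bounded by $A$ on the strip $|\Im\theta|\le1/N$.
Suppose that $h(\theta)=0$ and $|\Im\theta|\le A^{-6}$.
Let $\theta_0$ be a multiple of $2\pi/N$ nearest to $\alpha=\Re\theta$.
Then
\[
|\alpha-\theta_0|^2\le4\sin^2(N\alpha/2)\le h(\alpha)\le A^{-5}.
\]
Hence $|\theta-\theta_0|\le A^{-2}$, and $h(\theta_0)\le1/A<N^{-2}$.
A nonzero term $C_{N_j}C_{N_k}$ at an $N$-th root of unity is at least $(m_jm_k)^{-2}\ge N^{-2}$.
Therefore $e^{\ii\theta_0}\in\mathcal Z$.

Every summand of $h$ is nonnegative on the real line and vanishes at $\theta_0$.
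Thus $h'(\theta_0)=0$ and $h''(\theta_0)\ge2N^2$.
Taylor's formula gives
\[
0=|h(\theta)|\ge|\theta-\theta_0|^2\bigl(N^2-A|\theta-\theta_0|/6\bigr),
\]
which forces $\theta=\theta_0$.

We conclude that the roots with $\bigl|\log|x|\bigr|\le A^{-6}$ are the points of $\mathcal Z$, each with multiplicity two.
Half of the remaining roots lie inside the unit circle, and these have modulus at most $1-A^{-6}/2$.
Take the least $b$ with $2^{-b}\le A^{-6}/4$, and let $\rho=1-2^{-b}$.
The promise holds, and the number of roots inside the circle is $N-|\mathcal Z|$.
\end{proof}

\begin{corollary}
If the task of Theorem~\ref{thm:count} can be carried out in time polynomial in $L$, $S$ and $\log n$, then every \#P function is computable in polynomial time.
\end{corollary}
\begin{proof}
Given an instance $f=\sum_jc_jx^{e_j}$ of Theorem~\ref{thm:hard}, of degree $D$, form the sum of power products
\[
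\sum_jc_j\,\rho^{e_j}(1+v)^{e_j}(1-v)^{D-e_j}.
\]
Its roots are the numbers $v=(\zeta-\rho)/(\zeta+\rho)$, where $\zeta$ runs over the roots of $f$.
We have $\Re v<0$ exactly when $|\zeta|<\rho$.
The promise gives $|v|\le2^{b+2}$ and $|\Re v|\ge2^{-b}/3$.
It suffices to count with $n=2^{2b+5}$ in the square of side $2^{b+3}$ whose right side is centred at the origin.
\end{proof}

\section{Conclusion and open questions}

Each root of a lacunary polynomial can be approximated in deterministic polynomial time, by its index in a fixed complete list.
Consequently SFTA contains only problems that are solvable in polynomial time.
For sums of power products, counting the roots in a square is easy with an inverse polynomial margin, and \#P-hard with an exponentially small one.

We have made no attempt to optimize the exponents in the running times, and it would be useful to know how small they can be.
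Our algorithms approximate roots but do not isolate them; isolation may require output of exponential size \cite{JS}.
For the same reason they do not decide whether a root is real.

The independence assumption in Definition~\ref{def:spp} is automatic for lacunary polynomials, and in general it can be tested by computing $W$.
Removing it would require control of the cancellation in sums of products of huge powers of rational numbers.
Finally, we do not know whether Theorem~\ref{thm:access} extends to two lacunary equations in two unknowns.
The first missing ingredient is a polynomial bound on intersection multiplicities, to play the role of \eqref{eq:jet}.

\begin{thebibliography}{99}
\bibitem{AGR} M.~Aldi, S.~Gharibian and D.~Rudolph. An unholy trinity: TFNP, polynomial systems, and the quantum satisfiability problem. arXiv:2412.19623.
\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.
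\bibitem{BZ} R.~P.~Brent and P.~Zimmermann. \emph{Modern Computer Arithmetic}. Cambridge University Press, 2010.
\bibitem{CKS} F.~Cucker, P.~Koiran and S.~Smale. A polynomial time algorithm for Diophantine equations in one variable. \emph{J. Symbolic Comput.} 27, 1999.
\bibitem{GKS} J.~von zur Gathen, M.~Karpinski and I.~Shparlinski. Counting curves and their projections. \emph{Comput. Complexity} 6, 1996.
\bibitem{JS} G.~Jindal and M.~Sagraloff. Efficiently computing real roots of sparse polynomials. \emph{Proc. ISSAC}, 2017. arXiv:1704.06979.
\bibitem{KPT} P.~Koiran, N.~Portier and S.~Tavenas. A Wronskian approach to the real $\tau$-conjecture. \emph{J. Symbolic Comput.} 68, 2015.
\bibitem{Len} H.~W.~Lenstra, Jr. Finding small degree factors of lacunary polynomials. In \emph{Number Theory in Progress}, vol.~1. De Gruyter, 1999.
\bibitem{LV} A.~Louis and S.~S.~Vempala. Accelerated Newton iteration: roots of black box polynomials and matrix eigenvalues. \emph{Proc. FOCS}, 2016. arXiv:1511.03186.
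\bibitem{Pan02} V.~Y.~Pan. Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. \emph{J. Symbolic Comput.} 33, 2002.
\bibitem{Pan18} V.~Y.~Pan. Polynomial root-finding and algebraic eigenvalue problem. arXiv:1805.12042.
\bibitem{Pla} D.~A.~Plaisted. New NP-hard and NP-complete polynomial and integer divisibility problems. \emph{Theoret. Comput. Sci.} 31, 1984.
\bibitem{RY} J.~M.~Rojas and Y.~Ye. On solving univariate sparse polynomials in logarithmic time. \emph{J. Complexity} 21, 2005.
\bibitem{Sch} A.~Sch\"onhage. The fundamental theorem of algebra in terms of computational complexity. Technical report, Universit\"at T\"ubingen, 1982.
\bibitem{Val} L.~G.~Valiant. The complexity of enumeration and reliability problems. \emph{SIAM J. Comput.} 8, 1979.
\bibitem{VP} M.~Voorhoeve and A.~J.~van der Poorten. Wronskian determinants and the zeros of certain functions. \emph{Indag. Math.} 37, 1975.
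\bibitem{Weyl} H.~Weyl. Randbemerkungen zu Hauptproblemen der Mathematik. \emph{Math. Z.} 20, 1924.
\bibitem{Wilf} H.~S.~Wilf. A global bisection algorithm for computing the zeros of polynomials in the complex plane. \emph{J. ACM} 25, 1978.
\bibitem{Yom} Y.~Yomdin. The geometry of critical and near-critical values of differentiable mappings. \emph{Math. Ann.} 264, 1983.
\end{thebibliography}

\end{document}
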